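# THE QUANTITATIVE OPPENHEIM CONJECTURE WITHOUT SYMMETRY AND THE SPECTRUM OF THE DISC

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
§1 Moving frames on the zero cone
§2 Moments of the height functions
§3 Short planes in the split case
§4 Equidistribution of the frames
§5 A quantitative Oppenheim theorem
§6 Pair correlation of integrable spectra

**Introduction**

In this paper we determine the distribution of the values at integer points of analytic homogeneous functions of degree two, and we apply the result to the Berry–Tabor conjecture. The model is the following theorem [12].

**Theorem (0.1) (Margulis)** *If a non-degenerate indefinite real quadratic form in $n\ge3$ variables is not proportional to a rational form, its values on $\mathbb Z^n$ are dense in $\mathbb R$.*

Yukie [18] asked which other homogeneous functions behave in this way, and treated a cubic form attached to the prehomogeneous vector space $\wedge^3\mathbb R^8$. His proof, like that of Margulis, needs a large stabilizer. So do the asymptotic formulas of Eskin–Margulis–Mozes [5], [6] for quadratic forms and of Kim–Oh [10] for determinants. A general homogeneous function has a finite stabilizer.

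A basic problem of spectral theory concerns such functions. The eigenvalues of a homogeneous quantum integrable system with two degrees of freedom typically have the form

$$\lambda_m=H(m)+H_0(m)+o(1),\qquad m\in(\mathbb Z^2+\xi)\cap S,\quad |m|\to\infty. \tag{0.2}$$

Here $S$ is a sector, $\xi\in\mathbb Q^2$, and $H>0$ and $H_0$ are homogeneous of degrees two and zero (see [2]). Let $D$ be the area of $\{m\in S\mid H(m)\le1\}$. Berry and Tabor [1] conjectured that, for a generic system and after symmetries are removed, the $\lambda_m$ have the local statistics of a Poisson process of density $D$. For pair correlation this says that, for all $a<b$,

$$\lim_{E\to\infty}\frac1E\,\#\{(m,m')\mid m\not\sim m',\ \lambda_m,\lambda_{m'}\le E,\ a\le\lambda_m-\lambda_{m'}\le b\}=D^2(b-a). \tag{0.3}$$

We write $m\sim m'$ if $m'=gm$ for some $g\in\mathrm{GL}(2)_{\mathbb Q}$ with $H\circ g=H$ near $m$. Thus (0.3) is a quantitative Oppenheim problem for $H(m)-H(m')$.

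For flat tori, where $H$ is a quadratic form, Sarnak [15] proved (0.3) almost everywhere, and Eskin–Margulis–Mozes [6] proved it under a Diophantine condition. Marklof [13] treated quadratic forms with Diophantine shifts, and Kim–Marklof–Welsh [9] treated three dimensional tori. Sinai [16] and Major [11] obtained Poisson laws for random curves $H=1$ of low regularity. To our knowledge, (0.3) was not known for any specific analytic $H$ other than a quadratic form.

**Question (0.4)** (1) *Does the quantitative Oppenheim theorem hold for functions with no continuous symmetry?*
(2) *Does* (0.3) *hold for such functions, and in particular for the circular billiard?*

Let $f$ be real analytic on an open cone $\mathcal C\subset\mathbb R^n\setminus\{0\}$, with $f(rx)=r^2f(x)$ for $r>0$. Put $Z=f^{-1}(0)$ and $Q_x=\frac12D^2f(x)$.

**Definition (0.5)** (1) *$f$ is non-degenerate if $Q_x$ is non-degenerate for all $x\in Z$. A point $x\in Z$ is split if $Q_x$ has signature $(2,2)$.*
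(2) *$f$ is irrational if no non-zero rational quadratic form vanishes on a non-empty open subset of $Z$.*
(3) *Let $n=4$. Then $Z$ is nowhere ruled if no non-empty open subset of $Z$ is a union of open subsets of two dimensional linear subspaces. A point is exceptional if it lies in an open subset of a rational two dimensional subspace on which $f$ vanishes.*

For $n\ge5$ no point is called exceptional. Let $\mu_Z$ be the surface measure on $Z$ divided by $|\nabla f|$. Our answer to Question (0.4)(1) is the following.

**Theorem (5.1)** *Let $n\ge4$, and let $f$ be non-degenerate and irrational. If $n=4$, suppose that $Z$ is nowhere ruled. Then for $\xi\in\mathbb Q^n$ and $F\in C_c(\mathcal C\times\mathbb R)$,*
$$\lim_{T\to\infty}T^{2-n}\sum_yF(y/T,f(y))=\int_Z\int_{\mathbb R}F(x,\tau)\,d\tau\,d\mu_Z(x),$$
*where $y$ runs over the non-exceptional points of $(\mathbb Z^n+\xi)\cap\mathcal C$.*

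For instance, if $\Phi$ is any non-singular real form of degree $d\ge3$ in $n\ge4$ variables, the theorem applies to $\Phi(x)/|x|^{d-2}$ away from the zeros of the Hessian determinant of $\Phi$. Geometrically, it counts rational points of height $T$ at distance of order $T^{-2}$ from a hypersurface. Huang [8] proved an asymptotic formula at distance $T^{-2+\epsilon}$. At the critical distance, Smith [17] obtained lower bounds from Ratner's theorems. The main difficulty here is the matching upper bound in signature $(2,2)$.

Now let $S\subset\mathbb R^2\setminus\{0\}$ be a closed sector, possibly the whole punctured plane. Let $H$ be positive, analytic and homogeneous of degree two on a connected open cone containing $S$.

**Condition (0.6)** (1) *The curvature of the curve $H=1$ has only simple zeros.*
(2) *There is no real matrix $X\ne0$ with $dH_m(Xm)=0$ for all $m$.*

On the whole punctured plane, (2) only says that $H$ is not a quadratic form. Our main results are the following two theorems. They involve no Diophantine condition and no averaging.

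**Theorem (6.3)** *If $H$ satisfies* (0.6), *$H_0$ is continuous on $S$, and $\lambda_m$ satisfies* (0.2), *then* (0.3) *holds.*

The Dirichlet eigenvalues of the unit disc, with the degeneracy $\nu\leftrightarrow-\nu$ removed, are $j_{\nu,l}^2$ for $\nu\ge0$, $l\ge1$. Here $j_{\nu,l}$ is the $l$-th positive zero of the Bessel function $J_\nu$.

**Theorem (6.5)** *The spectrum of the disc has Poisson pair correlation. That is, for all $a<b$,*
$$\#\{(\nu,l)\ne(\nu',l')\mid j_{\nu,l}^2,\,j_{\nu',l'}^2\le E,\ a\le j_{\nu,l}^2-j_{\nu',l'}^2\le b\}\sim\frac{b-a}{64}\,E.$$

We replace the missing stabilizer by the orthogonal group of $Q_x$, which moves with $x$. The lattices attached to the tangent planes of $Z$ are of the kind used by Elkies [4] and Smith [17]. In §2 we adapt the height inequalities of [5]. In §3 we bound the contribution of short planes by following them along the asymptotic curves of $Z$. Our persistent planes correspond to the quasinull subspaces of [6]. In §4 we use the linearization method of Dani–Margulis [3] and a consequence of Ratner's theorem proved in [5]. The theorems are proved in §§5, 6.

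## §1 Moving frames on the zero cone

In §§1–5, $n\ge4$, $f$ is non-degenerate, and $Z$ is nowhere ruled if $n=4$. Irrationality is not used before §4.

Euler's relation gives $Q_x(x)=f(x)$ and $2Q_x(x,\cdot)=df_x$. So non-degeneracy at $x\in Z$ means that $df_x\ne0$ and that $Q_x$ is non-degenerate on $\ker df_x/\mathbb Rx$. The latter form is the second fundamental form of the projective hypersurface defined by $Z$.

We write $v=(v_0,v',v_\infty)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$ and $e_0=(1,0,0)$. For a non-degenerate quadratic form $q$ on $\mathbb R^{n-2}$, we put

$$\begin{aligned}Q(v)&=v_0v_\infty-q(v'),& a_tv&=(t^{-1}v_0,v',tv_\infty),\\ N(\sigma)v&=(0,v_0\sigma,2q(v',\sigma)),& u(\sigma)&=\exp N(\sigma).\end{aligned}\tag{1.1}$$

Both $a_t$ and $u(\sigma)$ preserve $Q$. A vector in a representation has *weight* $j$ if $a_t$ multiplies it by $t^j$. Under conjugation, $N(\sigma)$ has weight one.

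By Witt's theorem, near any ray of $Z$ we can find $q$, a small closed cube $I\subset\mathbb R^{n-2}$, and analytic functions $g(s)\in\mathrm{SL}(n)_{\mathbb R}$ and $\ell(s)>0$ on a neighborhood of $I$ with the following properties. If $x(s)=g(s)^{-1}e_0$, then $(r,s)\mapsto rx(s)$ parametrizes $Z$ near the ray, and

$$Q_{x(s)}=\ell(s)\,Q\circ g(s).\tag{1.2}$$

We call this a *chart*. The tangent hyperplane at $x(s)$ is $g(s)^{-1}\{v_\infty=0\}$. A *segment* will mean a full segment of $I$ parallel to a coordinate axis.

**Lemma (1.3)** *There is an analytic $\omega_s\in\mathrm{GL}(n-2)_{\mathbb R}$ such that $(\partial_\sigma g)g^{-1}-N(\omega_s\sigma)$ has only weights $\le0$. For bounded $\sigma$ and $1\le L^2\le t$,*

$$a_{Lt}\,g(s+\sigma/t)=h\,a_Lu(\omega_s\sigma)\,a_tg(s),\qquad h^{\pm1}=1+O(L^2/t).\tag{1.4}$$

*Proof.* Put $X=(\partial_\sigma g)g^{-1}$. The vector $\partial_\sigma x=-g^{-1}Xe_0$ is tangent to $Z$. So $(Xe_0)_\infty=0$, and $X$ has no component of weight two. Define $\omega_s\sigma=(Xe_0)'$. This map is invertible because the parametrization is an immersion.

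If $v_\infty=0$, then $df_{x(s)}(g(s)^{-1}v)=0$ for all $s$. Differentiating and using (1.2), we get
$$(Xv)_\infty=-2Q(Xe_0,v)=2q(\omega_s\sigma,v').$$
So the weight one component of $X$ is $N(\omega_s\sigma)$.

It follows that $Y(\tau)=a_tg(s+\tau\sigma/t)g(s)^{-1}a_t^{-1}$ satisfies $Y'=(N(\omega_s\sigma)+O(1/t))Y$ and $Y(0)=1$. This gives (1.4) for $L=1$. Conjugation by $a_L$ multiplies the error by at most $L^2$. $\square$

The proof shows that the line $\mathbb Rx(s)$ and the tangent hyperplane both depend on $s$ by immersions. We take $I$ small enough that both maps are injective.

In a split chart we take $q(\sigma)=\sigma_1\sigma_2$. The two components of $\omega$ are independent one-forms in two variables, so each has an analytic integrating factor. After a change of the coordinates $s$, we may therefore assume that $\omega_s=\mathrm{diag}(\omega_1,\omega_2)$. The segments are then the asymptotic curves.

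We need two lemmas on intervals. The first is a known type of Remez inequality (see [7]). We use the standard sublevel estimate: if $|\phi^{(i)}|\ge1$ on an interval and $i\ge1$, then $|\{|\phi|\le\rho\}|\ll_i\rho^{1/i}$.

**Lemma (1.5)** *Let $\phi(\tau,w)$ be analytic near $J_0\times W$, where $J_0$ is a compact interval and $W$ is compact. There is $\eta>0$ such that, uniformly in $w\in W$, intervals $J\subset J_0$ and $\rho>0$,*
$$|\{\tau\in J\mid|\phi(\tau,w)|<\rho\sup\nolimits_J|\phi(\cdot,w)|\}|\ll\rho^\eta|J|.$$

*Proof.* Rings of analytic germs are Noetherian. So near each point, every sufficiently high $\tau$-derivative of $\phi$ lies in the ideal generated by the lower ones. By compactness, $|\partial^k\phi|\ll\max_{i<k}|\partial^i\phi|$ on $J_0\times W$ for some $k$. This remains true when $J$ is rescaled to $[0,1]$.

By Gronwall's inequality, $\max_{i<k}|\partial^i\phi|$ then has a constant order of magnitude $B\gg\sup|\phi|$ on $[0,1]$. So $[0,1]$ splits into $O(1)$ intervals, on each of which one derivative of order less than $k$ is $\gg B$. We apply the sublevel estimate on each of them. $\square$

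The lemma extends to vector valued functions by choosing the largest coordinate. It applies uniformly to the restrictions to segments of all functions in a fixed finite dimensional space of analytic functions.

**Lemma (1.6)** *If each interval of a family contains a point belonging to no other, the sum of their lengths is at most twice the measure of their union.*

*Proof.* Among three intervals with a common point, one is covered by the other two. So no point lies in three members of the family. $\square$

## §2 Moments of the height functions

For a subgroup $U$ of a unimodular lattice $\Lambda$, let $p_U$ be the wedge product of a basis and $d(U)=\|p_U\|$. We put $d(0)=1$. Let $\alpha_i(\Lambda)$ be the maximum of $1/d(U)$ over subgroups of rank $i$, and $\alpha=\max_{0\le i\le n}\alpha_i$. We use the standard inequalities

$$d(U\cap U')\,d(U+U')\le d(U)\,d(U'),\tag{2.1}$$

$$\#\{v\in\Lambda\mid|v|\le R\}\ll R^n+R^{n-1}\alpha(\Lambda)\qquad(R\gg1).\tag{2.2}$$

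In §§2, 3 we fix a chart and put
$$A=\alpha(\Lambda),\qquad\Lambda_{t,s}=a_tg(s)\Lambda,\qquad d_{t,s}(U)=\|a_tg(s)p_U\|.$$
Implied constants are independent of $\Lambda$ and of $t\ge1$.

In the split case, $Q$ is the determinant on $\mathbb R^2\otimes\mathbb R^2$, and $\wedge^2\mathbb R^4=V_1\oplus V_2$ is the orthogonal sum of the symmetric squares of the two factors. We write $p=p_1+p_2$ accordingly. Each $V_j$ has weights $-1,0,1$. Put $N(\sigma)=\sigma_1N_1+\sigma_2N_2$. Then $N_j$ is a regular nilpotent on $V_j$ and is zero on the other summand.

The weight one coordinate of $u(\sigma)p_j$ is therefore a polynomial in $\sigma_j$ of degree at most two and of norm $\asymp\|p_j\|$. For $\sigma_j$ in a bounded interval, we get

$$|\{\sigma_j\mid\|a_Lu(\sigma)p_j\|\le r\}|\ll\bigl(r/(L\|p_j\|)\bigr)^{1/2}.\tag{2.3}$$

We call $\theta$ *admissible for* $i$ if $0<\theta<2$, except that for $i=2$ in the split case we require $\frac12<\theta<1$.

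**Lemma (2.4)** *Let $0<i<n$, let $\theta$ be admissible for $i$, and let $B$ be a ball. Then $\int_B\|a_Lu(\sigma)p\|^{-\theta}d\sigma\to0$ as $L\to\infty$, uniformly for decomposable unit vectors $p\in\wedge^i\mathbb R^n$.*

*Proof.* For $i=2$ in the split case, (2.3) and $\|a_Lu(\sigma)p\|\gg1/L$ bound the integral by $O(L^{\theta-1})$.

In all other cases, [5, Proposition 5.4] is the same statement for $\int_K\|a_Lkp\|^{-\theta}dk$, where $K$ is the standard maximal compact subgroup of $\mathrm{SO}(Q)$. By the Iwasawa decomposition, $u(\sigma)=b(\sigma)k(\sigma)$ with $a_Lb(\sigma)a_L^{-1}$ bounded for $L\ge1$ and $\sigma\in B$. The map $\sigma\mapsto k(\sigma)$ is a coordinate chart on the quotient of $K$ by the centralizer of $\{a_t\}$ in $K$. So our integral is bounded by a constant times the integral over $K$. $\square$

**Proposition (2.5)** *In a non-split chart, $\int_I\alpha(\Lambda_{t,s})^{3/2}ds\ll A^{3/2}$. In a split chart, with $\beta=\max(\alpha_1,\alpha_3)$ and $0<\epsilon<\frac12$,*
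$$\int_I\alpha(\Lambda_{t,s})^{1-\epsilon}ds\ll_\epsilon A^{1-\epsilon},\qquad\int_I\beta(\Lambda_{t,s})^{3/2}ds\ll A^{3/2}.$$

*Proof.* Let $\theta$ be admissible for $i$. We claim that, for $L$ large and $t$ large in terms of $L$,

$$\int_I\alpha_i(\Lambda_{Lt,s})^\theta ds\le\frac14\int_I\alpha_i(\Lambda_{t,s})^\theta ds+C_L\int_I\max_{j\ge1}(\alpha_{i-j}\alpha_{i+j})(\Lambda_{t,s})^{\theta/2}ds.\tag{2.6}$$

Divide $I$ into equal cubes of side $\asymp1/t$. Consider one of them, with center $s_0$, and put $\Lambda'=\Lambda_{t,s_0}$. By (1.4), on this cube $\Lambda_{t,s}$ differs from $\Lambda'$, and $\Lambda_{Lt,s}$ differs from $a_Lu(t\omega_{s_0}(s-s_0))\Lambda'$, by matrices bounded independently of $L$.

Let $U$ attain $\alpha_i(\Lambda')$. If $U$ attains $\alpha_i(\Lambda_{Lt,s})$ throughout the cube, Lemma (2.4) gives the first term of (2.6). Otherwise a second primitive subgroup $U'$ of rank $i$ has $d(U')\ll_Ld(U)$ in $\Lambda'$. By (2.1), $\alpha_i^2\ll_L\alpha_{i-j}\alpha_{i+j}$ at $\Lambda'$ for some $j\ge1$. This gives the second term, and proves (2.6).

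Suppose that $\theta$ is admissible for all $i$. Put $m_i=c^{\,i(n-i)}\alpha_i^\theta$ with $c>0$ small. Then
$$c^{\,i(n-i)}(\alpha_{i-j}\alpha_{i+j})^{\theta/2}=c^{\,j^2}(m_{i-j}m_{i+j})^{1/2}.$$
So $G(t)=\int_I\sum_im_i(\Lambda_{t,s})ds$ satisfies $G(Lt)\le\frac12G(t)+O(1)$ for large $t$. Since $G(t)\ll A^\theta$ for bounded $t$, the same bound holds for all $t$. This proves the assertions on $\alpha$.

For $\beta$, we iterate (2.6) with $i=1,3$ and $\theta=\frac32$. The last integrand is then $\alpha_2^{3/4}$, whose integral is already bounded. $\square$

## §3 Short planes in the split case

Proposition (2.5) just fails to bound the first moment of $\alpha_2$ in a split chart. In this section we bound it. Until Corollary (3.6) the chart is split, and a *plane* is a primitive subgroup of $\Lambda$ of rank two. We put $\delta=c_0/A$, where $c_0$ is a small constant fixed in the proof of Lemma (3.2).

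**Definition (3.1)** *A plane $U$ is persistent if, for some $t\ge1$, we have $d_{t,s}(U)\le\delta$ at every point $s$ of some segment.*

**Lemma (3.2)** *The sum of $1/d(U)$ over all persistent planes is $O(A)$.*

*Proof.* By symmetry we consider segments in the $s_1$-direction. Let $h\le d(U)<2h$, where $h$ is a power of two, and put $t_0=h/\delta$. Since $d(U)\ge1/A$, we have $t_0\ge1/(2c_0)$.

On the segment of Definition (3.1), the components of $g(s)p_U$ of weights $-1,0,1$ have norms at most $\delta t,\delta,\delta/t$. Its total norm is $\asymp h$. Hence $t\gg t_0$, and $d_{t_0,s}(U)\ll\delta$ on the segment. By (1.4), this bound holds on a strip $\Sigma_U\subset I$ of parallel segments, of width $1/t_0$.

We claim that, for fixed $h$, these strips are disjoint. Otherwise two planes $U\ne U'$ satisfy
$$d_{t_0,s}(U\cap U')\,d_{t_0,s}(U+U')\ll\delta^2$$
on a whole segment, by (2.1). If $U\cap U'=0$, the left side is at least one, which is impossible for small $c_0$. So $U\cap U'$ and $U+U'$ are represented by a vector $y$ and a trivector $y^*$, both of norm at least $1/A$.

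The only direction contracted by $a_{t_0}$ in $\mathbb R^4$ is $e_0$. The only one in $\wedge^3\mathbb R^4$ represents $\{v_\infty=0\}$. Therefore $\|a_{t_0}g(s)y\|\gg\|y\|$ unless the direction of $y$ is close to $\mathbb Rx(s)$. Similarly, $\|a_{t_0}g(s)y^*\|\gg\|y^*\|$ unless the hyperplane of $y^*$ is close to the tangent hyperplane. Each exception can occur at no more than one of the two endpoints and the midpoint of the segment. At a remaining point we get $A^{-2}\ll\delta^2$, which is false for small $c_0$. This proves the claim.

Since $Z$ is nowhere ruled, there are $\tau_1,\tau_2,\tau_3$ such that
$$\Delta(s_2)=x(\tau_1,s_2)\wedge x(\tau_2,s_2)\wedge x(\tau_3,s_2)$$
is not identically zero. Bivectors of weight $-1$ are divisible by $e_0$. So on $\Sigma_U$ we have $\|x(s)\wedge p_U\|\ll\delta$. Thus $x(s)$ is within $O(1/t_0)$ of $\mathbb RU$, and $\|\Delta(s_2)\|\ll1/t_0$.

By Lemma (1.5), the strips have total width $O(t_0^{-\eta})$. So there are $O(t_0^{1-\eta})$ of them, and their planes contribute $O(\delta^{-1}t_0^{-\eta})$ to the sum. Summing over $h$ proves the lemma. $\square$

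**Lemma (3.3)** *For every plane $U$, we have $\int_Id_{t,s}(U)^{-1}ds\ll1/d(U)$.*

*Proof.* Decompose $p(s)=g(s)p_U/d(U)$ by weight as $p^-+p^0+p^+$. By Lemma (1.3), for $j=1,2$,
$$\partial_jp^+=\omega_jN_jp^0+O(\|p^+\|),\qquad\partial_j^2p^+=\omega_j^2N_j^2p^-+O(\|p^0\|+\|p^+\|).$$
So at each point one of the $\partial_j^ip^+$ with $i\le2$ has norm $\gg1$. The third derivatives are bounded. Dividing $I$ into $O(1)$ squares and using the sublevel estimate, we get $|\{\|p^+\|\le\rho\}|\ll\rho^{1/2}$.

Now $\|a_tp\|\gg\max(t^{-1},t\|p^+\|)$. Hence $\int_I\|a_tp\|^{-1}ds\ll\sum_rr^{-1}(r/t)^{1/2}\ll1$, where $r\gg1/t$ runs over powers of two. $\square$

Let $\alpha^\flat(t,s)$ be the supremum of $1/d_{t,s}(U)$ over the planes which are not persistent. The following is the main estimate of this paper.

**Proposition (3.4)** *There are $C,\eta_1>0$ such that, for all $t\ge1$ and $M\ge CA^2$,*
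$$|\{s\in I\mid\alpha^\flat(t,s)\ge M\}|\ll A^{3/2}M^{-1-\eta_1}.$$

*Proof.* Since $\alpha^\flat\ll tA$, we may assume $t\gg M^{1/2}$. Put $L=M^{1/10}$ and $t'=t/L$, so that $t'\ge L^2$. For a plane $U$, write $p(s)=a_{t'}g(s)p_U$.

Divide $I$ into equal squares of side $\asymp1/t'$, which we call cells. If $d_{t,s}(U)\le1/M$ at a point of a cell, then $\|p\|\le r_0$ on that cell, where $r_0=C_1L/M$ for a constant $C_1$. We take $C$ so large that $3r_0\le\delta$.

Let $\mathcal B$ be the set of $s$ at which two distinct planes have $\|p(s)\|\le3r_0$. By (2.1), $\beta(\Lambda_{t',s})\gg1/r_0$ on every cell meeting $\mathcal B$. By Proposition (2.5), these cells have total measure $O(A^{3/2}M^{-27/20})$. We discard them.

For $r\le r_0$ and $\rho>0$, let $E(r,\rho)$ be the set of $s\notin\mathcal B$ at which some non-persistent plane has $\|p\|\le r$ and $\min(\|p_1\|,\|p_2\|)\le\rho r$. We claim that

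$$|E(r,\rho)|\ll_\epsilon A\,r^{1-\epsilon}\rho^\eta.\tag{3.5}$$

By symmetry, consider the points where $\|p_1\|\le\rho r$, and fix a segment in the $s_1$-direction. For each such point on the segment, with its plane $U$, let $J$ be the component of $\{\|p\|<3r\}$ in the segment which contains it. Since $U$ is not persistent, $\|p\|=3r$ at an endpoint of $J$.

By Lemma (1.3), $\partial_1p=(t'\omega_1N_1+O(1))p$. The image of $N_1$ lies in $V_1$, so $\partial_1p_2=O(r)$ on $J$. As $I$ is small, $\|p_2\|\le2r$ on $J$. Therefore $\sup_J\|p_1\|\ge r$, and Lemma (1.5) gives
$$|\{s\in J\mid\|p_1\|\le\rho r\}|\ll\rho^\eta|J|.$$
Each of the intervals $J$ contains a point outside $\mathcal B$, and this point lies in no other. By Lemma (1.6), their total length is at most twice the measure of the part of the segment where $\alpha(\Lambda_{t',s})>1/(3r)$. Integrating over $s_2$ and using Proposition (2.5), we obtain (3.5).

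Now consider a remaining cell on which $\alpha^\flat(t,s)\ge M$ somewhere. Only one plane $U$ can be responsible. Choose $r=2^{-j}r_0$, $j\ge0$, so that $r\ll\|p\|\le r$ on the cell. By (1.4) and (2.3), the proportion of the cell on which $d_{t,s}(U)\le1/M$ is
$$\ll\prod_{i=1,2}\min\bigl(1,(LM\|p_i\|)^{-1/2}\bigr),$$
where $p_1,p_2$ are taken at the center. There are two cases.

Suppose first that $\min_i\|p_i\|\le r/L$ at the center. By (1.4), the cell lies in $E(r,O(1/L))$. The proportion is $O((LMr)^{-1/2})$. By (3.5), these cells contribute
$$\ll\sum_rA\,r^{1-\epsilon}L^{-\eta}(LMr)^{-1/2}\ll AL^{-\eta}M^{-1+\epsilon}.$$

Otherwise the proportion is $O((LMr)^{-1/2}(Mr)^{-1/4})$. By Proposition (2.5), the cells with a given $r$ have total measure $O(Ar^{1-\epsilon})$. So these cells contribute
$$\ll\sum_rA\,r^{1-\epsilon}(LMr)^{-1/2}(Mr)^{-1/4}\ll AL^{-1/4}M^{-1+\epsilon}.$$
Since $L=M^{1/10}$, the proposition follows on taking $\epsilon$ small. $\square$

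We now return to arbitrary signature.

**Corollary (3.6)** *Let $\mathcal K\subset\mathcal C$ be compact and $\epsilon>0$. For all unimodular $\Lambda$ and $1\ll R\ll T$,*
$$\#\{y\in\Lambda\cap T\mathcal K\mid|f(y)|\le R^2\}\ll T^{n-2}\bigl(R^2+R\,\alpha(\Lambda)^{1+\epsilon}\bigr).$$
*If $f=f_0$ belongs to a family $f_w$ of homogeneous functions of degree two, analytic in $(x,w)$ near $\mathcal K\times\{0\}$, then the bound holds for $f_w$ uniformly for small $w$.*

*Proof.* We first show that $\int_I\alpha(\Lambda_{t,s})ds\ll A^{1+\epsilon}$ in every chart. In a non-split chart this follows from Proposition (2.5). In a split chart, $\beta$ contributes $O(A)$ by the same proposition, and the persistent planes contribute $O(A)$ by Lemmas (3.2), (3.3). For $M\ge CA^2$, Propositions (2.5), (3.4) give
$$\int_I\alpha^\flat ds\ll_{\epsilon'}M^{\epsilon'}A+A^{3/2}M^{-\eta_1}.$$
We take $M=CA^{2+2/\eta_1}$ and $\epsilon'$ small.

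If $R\gg T$, the corollary follows from (2.2). Otherwise each $y$ being counted equals $g(s)^{-1}(y_0,0,y_\infty)$ in one of finitely many charts, with $y_0\asymp T$ and $y_\infty\ll R^2/T$. Put $t=T/R$. By (1.4), $|a_tg(s')y|\ll R$ whenever $|s'-s|\le1/t$. By (2.2), the number of such $y$ in one chart is
$$\ll t^{n-2}\int_I\bigl(R^n+R^{n-1}\alpha(\Lambda_{t,s})\bigr)ds.$$
This is the required bound.

In a family, the charts can be chosen analytic in $w$ as well. Lemma (1.5) allows $w$ as a parameter, and $\sup\|\Delta\|$ in Lemma (3.2) stays bounded below for small $w$. So all constants are uniform. $\square$

## §4 Equidistribution of the frames

In §§4, 5, $f$ is irrational. Let $\Gamma$ be a principal congruence subgroup of $\mathrm{SL}(n)_{\mathbb Z}$, and give $X=\mathrm{SL}(n)_{\mathbb R}/\Gamma$ its invariant probability measure. We use the following consequence of Ratner's theorem [5, Theorem 4.4].

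**Theorem (4.1) (Eskin–Margulis–Mozes)** *Let $\phi\in C_c(X)$, let $\psi$ be a continuous probability density on $K$, let $\mathcal D\subset X$ be compact, and let $\epsilon>0$. There are finitely many closed $\mathrm{SO}(Q)$-orbits of finite volume such that, for every compact $\mathcal D'\subset\mathcal D$ disjoint from them and all sufficiently large $L$,*
$$\Bigl|\int_K\phi(a_Lkz)\psi(k)\,dk-\int_X\phi\Bigr|\le\epsilon\qquad\text{for all }z\in\mathcal D'.$$

By the Borel density theorem, for each such orbit there is $c\ne0$ such that $cQ\circ h$ has integer coefficients at every point $h\Gamma$ of the orbit.

**Lemma (4.2)** *Let $\mathcal D_0$ be a compact subset of such an orbit and $\epsilon>0$. Then $\mathcal D_0$ has an open neighborhood $\mathcal N$ with*
$$\limsup_{t\to\infty}|\{s\in I\mid a_tg(s)\Gamma\in\mathcal N\}|\le\epsilon.$$

*Proof.* Fix a relatively compact open neighborhood $\mathcal N_0$ of $\mathcal D_0$. There is $0<\delta_0<\|cQ\|$ such that, for $h\Gamma\in\mathcal N_0$, at most one integral quadratic form $P$ satisfies $\|P\circ h^{-1}-cQ\|<\delta_0$. For $0<\rho<1$, let $\mathcal N$ be the part of $\mathcal N_0$ where some $P$ satisfies this with $\rho\delta_0$ in place of $\delta_0$. Put
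$$\phi_P(s)=\|P\circ(a_tg(s))^{-1}-cQ\|.$$

Since $f$ is analytic and irrational, for almost every segment $\Sigma$ in the $s_1$-direction no non-zero rational quadratic form vanishes on $x(\Sigma)$. Fix such a segment. We claim that, for large $t$, no $P$ has $\phi_P<\delta_0$ on all of $\Sigma$.

Such a $P$ is non-zero and satisfies $P(x(s))=O(t^{-2})$ on $\Sigma$. Its restrictions to the tangent hyperplanes along $\Sigma$ are bounded, because $a_t$ does not expand $\{v_\infty=0\}$. A quadratic form is determined by its restrictions to three distinct hyperplanes. So $P$ lies in a finite set independent of $t$. If one $P$ occurred for arbitrarily large $t$, it would vanish on $x(\Sigma)$. This proves the claim.

For each $s\in\Sigma$ with $a_tg(s)\Gamma\in\mathcal N$, take its form $P$ and the component $J\ni s$ of $\{\phi_P<\delta_0\}$ in $\Sigma$. By the claim, $\sup_J\phi_P=\delta_0$. The point $s$ lies in no other such interval. By Lemmas (1.5), (1.6), the set of these $s$ has measure $O(\rho^\eta)$. We integrate over the segments, apply Fatou's lemma, and take $\rho$ small. $\square$

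**Proposition (4.3)** *For $\phi\in C_c(I\times X)$,*
$$\lim_{t\to\infty}\int_I\phi(s,a_tg(s)\Gamma)\,ds=\int_I\int_X\phi.$$

*Proof.* Subcubes of $I$ are charts, so we may assume that $\phi$ does not depend on $s$. Let $\epsilon>0$. By Proposition (2.5) and Mahler's criterion, there is a compact $\mathcal D\subset X$ which, for every $t$, contains $a_tg(s)\Gamma$ outside a set of $s$ of measure $\epsilon$.

Every $k\in K$ near $1$ can be written as $b\,u(\sigma(k))$, where $a_Lba_L^{-1}$ is near $1$ for all $L\ge1$. Choose $\psi$ supported so near $1$ that $|\phi(a_Lkz)-\phi(a_Lu(\sigma(k))z)|\le\epsilon$ on its support, for all $L\ge1$ and $z\in X$. By Theorem (4.1) and Lemma (4.2), there is $L$ such that, for large $t$,
$$\Bigl|\int_K\phi\bigl(a_Lu(\sigma(k))a_tg(s)\Gamma\bigr)\psi(k)\,dk-\int_X\phi\Bigr|\le2\epsilon$$
outside a set of $s$ of measure $O(\epsilon)$.

By (1.4), the value of $\phi$ in the first integral is $\phi(a_{Lt}g(s+\omega_s^{-1}\sigma(k)/t)\Gamma)+o(1)$ as $t\to\infty$. The map $s\mapsto s+\omega_s^{-1}\sigma(k)/t$ tends to the identity in $C^1$. Integrating over $s$ gives
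$$\int_I\phi(a_{Lt}g(s)\Gamma)\,ds=|I|\int_X\phi+O(\epsilon)+o(1).$$
This proves the proposition. $\square$

## §5 A quantitative Oppenheim theorem

We now count lattice points.

**Theorem (5.1)** *Let $n\ge4$, and let $f$ be non-degenerate and irrational. If $n=4$, suppose that $Z$ is nowhere ruled. Then for $\xi\in\mathbb Q^n$ and $F\in C_c(\mathcal C\times\mathbb R)$,*
$$\lim_{T\to\infty}T^{2-n}\sum_yF(y/T,f(y))=\int_Z\int_{\mathbb R}F(x,\tau)\,d\tau\,d\mu_Z(x),$$
*where $y$ runs over the non-exceptional points of $(\mathbb Z^n+\xi)\cap\mathcal C$.*

*Proof.* Denote the right side by $\mathcal I$. We may assume $F\ge0$. A part of $F$ supported away from $Z\times\mathbb R$ contributes nothing for large $T$. By a partition of unity, we may assume that the first variable of $F$ is confined to a small neighborhood of a point of $Z$ interior to a chart.

Choose $\chi\in C_c(\mathbb R^{n-2})$ with $\chi\ge0$ and integral one. Put
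$$\Psi(s,v)=F\bigl(v_0x(s),\ell(s)Q(v)\bigr)\,\chi(v')\,v_0^{n-2}\,|\det\omega_s|$$
for $v_0>0$, and $\Psi=0$ otherwise. Then $\Psi$ is continuous with compact support. We claim that, uniformly in $y$,

$$F(y/T,f(y))=T^{n-2}\int_I\Psi(s,a_Tg(s)y)\,ds+o(1).\tag{5.2}$$

Both $F(y/T,f(y))$ and the integral vanish unless $y=g(s_y)^{-1}(Tr,0,z/T)$ with $r\asymp1$ and $z\ll1$. In that case only $s=s_y+\sigma/T$ with $\sigma\ll1$ contributes. Taylor's formula gives $f(y)=\ell(s_y)rz+o(1)$. By (1.4),
$$a_Tg(s)y=u(\omega_{s_y}\sigma)(r,0,z)+o(1).$$
The main term on the right has $v_0=r$, $v'=r\omega_{s_y}\sigma$ and $Q(v)=rz$. Integrating over $\sigma$ proves (5.2).

By Corollary (3.6), the errors in (5.2) add up to $o(T^{n-2})$ over $\mathbb Z^n+\xi$. Integrating (5.2) over $y$ and using the coarea formula, we get $\iint\Psi\,dv\,ds=\mathcal I$.

Choose $\Gamma$ preserving $\mathbb Z^n+\xi$, and put $\widehat\Psi(s,h\Gamma)=\sum_{y\in\mathbb Z^n+\xi}\Psi(s,hy)$. Siegel's formula gives $\int_I\int_X\widehat\Psi=\mathcal I$. (The formula holds for a rational coset because the mean of the counting measures on $\mathbb R^n\setminus\{0\}$ is an invariant Radon measure of density one.)

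Let $\zeta_M\in C_c(X)$ take values in $[0,1]$ and equal one where $\alpha\le M$. By Proposition (4.3),

$$\lim_{M\to\infty}\lim_{T\to\infty}\int_I(\zeta_M\widehat\Psi)(s,a_Tg(s)\Gamma)\,ds=\mathcal I.\tag{5.3}$$

Suppose that $F(x,0)=0$ for all $x$. Then exceptional points contribute nothing, and (5.2), (5.3) show that the lower limit in the theorem is at least $\mathcal I$. Approximation from below extends this to all $F\ge0$.

It remains to prove the upper bound. We take $\Lambda=\mathbb Z^n$ in §§2, 3. Since $\mathbb Z^n+\xi$ lies in a fixed multiple of $\Lambda$, we have $\widehat\Psi\ll\alpha$. In a non-split chart, the set where $\alpha(\Lambda_{T,s})>M$ contributes $O(M^{-1/2})$ by Proposition (2.5), and we are done.

In a split chart, let $\epsilon>0$. By Lemma (3.2), there is a finite set $\mathcal F$ of persistent planes such that $\sum'1/d(U)<\epsilon$, where $\sum'$ runs over the other persistent planes.

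For $U\in\mathcal F$, a non-exceptional point $y\in\mathbb RU$ lies in a component of $\mathbb RU\cap\mathcal C$ on which $f$ is not identically zero. If $y$ contributes to the sum, $y/T$ is within $o(1)$ of a fixed compact null subset of $\mathbb RU$. So such points contribute $o(T^2)$.

Let $\widehat\Psi_{\mathcal F}$ be the sum defining $\widehat\Psi(s,a_Tg(s)\Gamma)$, with the points of $\bigcup_{U\in\mathcal F}\mathbb RU$ omitted. Suppose that $\alpha_2(\Lambda_{T,s})$ is attained at some $U\in\mathcal F$ and that $\widehat\Psi_{\mathcal F}\ne0$. Then $\Lambda_{T,s}$ has a bounded vector outside that plane, so $\alpha_3\gg\alpha_2$. Therefore in all cases
$$\widehat\Psi_{\mathcal F}\ll1+\beta(\Lambda_{T,s})+\alpha^\flat(T,s)+{\sum}'\,d_{T,s}(U)^{-1}.$$
By Propositions (2.5), (3.4), the first three terms are uniformly integrable as $T$ varies. By Lemma (3.3), the last has integral $O(\epsilon)$. So for large $M$, the integral of $\widehat\Psi_{\mathcal F}$ over $\{\alpha>M\}$ is $O(\epsilon)$, uniformly in $T$. With (5.2) and (5.3), this bounds the upper limit by $\mathcal I+O(\epsilon)$. $\square$

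## §6 Pair correlation of integrable spectra

In this section we prove Theorems (6.3) and (6.5). We first check the hypotheses of Theorem (5.1), and then treat the directions where they fail.

**Lemma (6.1)** *Let $H$ satisfy* (0.6), *and remove the rays through the inflection points from its domain. Then $f(m,m')=H(m)-H(m')$ satisfies the hypotheses of Theorem* (5.1). *A point $(m,m')$ is exceptional if and only if $m\sim m'$.*

*Proof.* With respect to $D^2H(m)$, the vector $m$ is positive and is orthogonal to the tangent of the level curve. So $D^2H$ is non-degenerate where the curvature is non-zero. Hence $f$ is non-degenerate.

Suppose that a non-zero quadratic form $P_1(m)+B(m,m')+P_2(m')$, with $B$ bilinear, vanishes on an open subset of $Z$. It then vanishes on a product of two arcs of $H=1$. The tangent vectors of each arc span $\mathbb R^2$, so differentiating along both arcs gives $B=0$. Then $P_1$ and $P_2$ are constant on their arcs. By analytic continuation $H$ is a quadratic form, contrary to (0.6)(2). So $f$ is irrational.

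The level curves of $H$ contain no straight segment. So a two dimensional subspace having an open subset in $Z$ is the graph of some $g\in\mathrm{GL}(2)_{\mathbb R}$ with $H\circ g=H$ locally. This proves the last assertion.

If an open subset of $Z$ were ruled, there would be uncountably many such $g$, and uncountably many would satisfy $H\circ g=H$ on the same disc. One of these would be the limit of a sequence $g_j$ of others. Any limit point $X$ of $(g_jg^{-1}-1)/\|g_jg^{-1}-1\|$ satisfies $dH_m(Xm)=0$ on an open set, contrary to (0.6)(2). $\square$

**Lemma (6.2)** *Suppose that, in linear coordinates $m=(x,y)$ and for small $r=x/y>0$,*
$$H(m)^{1/2}=y\bigl(1+r^\gamma\psi(r^{1/3})\bigr),$$
*where $\psi$ is analytic at $0$ and $\psi(0)\ne0$. Let $\epsilon>0$ be small, and assume one of the following.*

(1) *$\gamma=3$, $W=1$ and $\epsilon\gg T^{-2/3}$.*
(2) *$\gamma=\frac23$, $W=\epsilon^{-4/3}$ and $\epsilon\gg T^{-1}$.*

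*Then among the points of $\mathbb Z^2+\xi$ with $T\le y\le2T$ and $\epsilon\le r\le2\epsilon$, the number of pairs with $|H(m)-H(m')|\ll W$ is $O(\epsilon^{1/4}T^2)$.*

*Proof.* Put $w=\epsilon^{1/3}$ and
$$z=(z_0,z_1,z_2,z_3)=\bigl(y,\ x/\epsilon,\ x'/\epsilon,\ (y-y')/\epsilon^\gamma\bigr),$$
$$f_w(z)=\epsilon^{-\gamma}y\bigl(H(m)^{1/2}-H(m')^{1/2}\bigr).$$
For our pairs, $|f_w(z)|\ll\epsilon^{-\gamma}W\ll T^2$. So $z/T$ lies in a fixed compact subset of $\{z_0,z_1,z_2>0\}$. There the family $f_w$ extends analytically to $w=0$, and
$$f_0(z)=z_0z_3+\psi(0)\,z_0^{2-\gamma}(z_1^\gamma-z_2^\gamma).$$

The zero set of $f_0$ is the cone over the graph of a non-zero multiple of $z_1^\gamma-z_2^\gamma$. This function has non-degenerate Hessian, so $f_0$ is non-degenerate. A line on the graph has direction $(1,c)$ in the $(z_1,z_2)$-plane, with $z_1^{\gamma-2}=c^2z_2^{\gamma-2}$ along it. This forces $z_2=cz_1$ and $c^\gamma=1$. So there is only one line, and Corollary (3.6) applies to the family.

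The points $z$ lie in $\mathrm{diag}(1,\epsilon^{-1},\epsilon^{-1},\epsilon^{-\gamma})\Lambda_0$ for a fixed lattice $\Lambda_0$. Multiplying by a constant times $\epsilon^{(2+\gamma)/4}$ gives a unimodular lattice $\Lambda$. Up to constants, the parameters in Corollary (3.6) are as follows.

| Case | Size of the points | $R$ | Bound for $\alpha(\Lambda)$ |
|---|---|---|---|
| (1) | $\epsilon^{5/4}T$ | $\epsilon^{-1/4}$ | $\epsilon^{-7/4}$ |
| (2) | $\epsilon^{2/3}T$ | $\epsilon^{-1/3}$ | $\epsilon^{-2/3}$ |

The lower bounds on $\epsilon$ say that $R$ is at most a constant times the size. For any $\epsilon'>0$, the corollary gives $O(\epsilon^{1/2-\epsilon'}T^2)$ in case (1) and $O(\epsilon^{1/3-\epsilon'}T^2)$ in case (2). $\square$

**Theorem (6.3)** *If $H$ satisfies* (0.6), *$H_0$ is continuous on $S$, and $\lambda_m$ satisfies* (0.2), *then* (0.3) *holds.*

*Proof.* For a finite set $Y$ of indices, put
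$$\mathcal E(Y)=\sum_{j\in\mathbb Z}\#\{m\in Y\mid j\le\lambda_m<j+1\}^2.$$
The function $\mathcal E^{1/2}$ is subadditive. By the Cauchy–Schwarz inequality, the number of $(m,m')\in Y\times Y'$ with $a\le\lambda_m-\lambda_{m'}\le b$ is $O(\mathcal E(Y)^{1/2}\mathcal E(Y')^{1/2})$.

Call the finitely many inflection rays in $S$ *bad*. In a closed subsector containing no bad ray, the indices with $|m|\asymp T$ have $\mathcal E\ll T^2$, by Lemma (6.1) and Corollary (3.6).

At a bad ray, let $y$ be the differential of $H^{1/2}$ on the ray, and let $x$ be a linear form vanishing on it. Lemma (6.2)(1) applies on either side of the ray. In the remaining range $y\asymp T$, $|r|\le T^{-2/3}$, there are $O(T^{4/3})$ indices and $H=y^2+O(1)$. Each has $O(T^{1/3})$ partners with $|\lambda_m-\lambda_{m'}|\le1$, so this range has $\mathcal E\ll T^{5/3}$.

Let $S_\epsilon$ be the part of $S$ at angle at least $\epsilon$ from the bad rays. Summing $\mathcal E^{1/2}$ over dyadic ranges, we get

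$$\mathcal E(\{|m|\le T\})\ll T^2,\qquad\mathcal E(\{|m|\le T,\ m\notin S_\epsilon\})\ll\epsilon^{1/4}T^2+T^{5/3}.\tag{6.4}$$

So we may restrict both indices in (0.3) to $\{m\in S_\epsilon\mid H(m)\ge\epsilon E\}$, with an error $O(\epsilon^{1/8}E)+o(E)$ in the count.

We apply Theorem (5.1) with $T=E^{1/2}$ and the shift $(\xi,\xi)$. Area in the plane is $dH\,d\vartheta$, where $\vartheta$ is a measure on directions with total mass $D$ on $S$. Hence $\mu_Z=dH\,d\vartheta\,d\vartheta'$. Up to the error $o(1)$ in (0.2), the conditions on a rescaled pair and on $\tau=f$ are
$$m,m'\in S_\epsilon,\qquad\epsilon\le H(m),H(m')\le1,\qquad a\le\tau+H_0(m)-H_0(m')\le b.$$
They define a compact set whose boundary is null for $\mu_Z\times d\tau$. We may therefore approximate its indicator function from above and below by continuous functions. The restricted count, divided by $E$, tends to $(1-\epsilon)\vartheta(S_\epsilon)^2(b-a)$. Letting $\epsilon\to0$ proves the theorem. $\square$

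**Theorem (6.5)** *For all $a<b$, as $E\to\infty$,*
$$\#\{(\nu,l)\ne(\nu',l')\mid j_{\nu,l}^2,\,j_{\nu',l'}^2\le E,\ a\le j_{\nu,l}^2-j_{\nu',l'}^2\le b\}\sim\frac{b-a}{64}\,E.$$

*Proof.* Define $H(\nu,\kappa)=\rho^2$ by
$$(\nu,\kappa)=\rho\,c(\theta),\qquad c(\theta)=\Bigl(\cos\theta,\ \frac{\sin\theta-\theta\cos\theta}\pi\Bigr),\qquad0<\theta<\pi.$$
The indices $m=(\nu,l-\frac14)$ are the points of $\mathbb Z^2+(0,-\frac14)$ in the sector $S$ given by $0<\theta\le\frac\pi2$. We have
$$\det(c,c')=\pi^{-1}\sin^2\theta,\qquad\det(c',c'')=-\pi^{-1}\sin^2\theta.$$
So $H$ is analytic, there are no inflection points, and $D=\frac1{2\pi}\int_0^{\pi/2}\sin^2\theta\,d\theta=\frac18$.

Suppose that $g\,c(\theta)=c(\varphi(\theta))$ on an interval, with $g\in\mathrm{GL}(2)_{\mathbb R}$. Comparing the two determinants gives
$$\det g\,\sin^2\theta=\varphi'\sin^2\varphi=(\varphi')^3\sin^2\varphi.$$
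Hence $\varphi'=\pm1$, and then $\varphi\equiv\pm\theta\pmod\pi$. So $\varphi=\theta$ or $\varphi=\pi-\theta$. This proves (0.6)(2). It also shows that two points of $S$ are equivalent only if they are equal.

We need two classical facts on Bessel zeros. Let $\nu=\rho\cos\theta$ be an integer, with $\epsilon\le\theta\le\frac\pi2$. Stationary phase in Bessel's integral gives Debye's expansion
$$J_\nu(\rho)=\Bigl(\frac2{\pi\rho\sin\theta}\Bigr)^{1/2}\Bigl(\cos\bigl(\pi\kappa-\tfrac\pi4-\rho^{-1}B(\theta)\bigr)+O(\rho^{-2})\Bigr)$$
uniformly in this range. Here $B$ is smooth, and the expansion may be differentiated in $\rho$. So the zeros are given by $\kappa=l-\frac14+B(\theta)/(\pi\rho)+O(\rho^{-2})$. The numbering is correct because $j_{\nu,l}=(l+\frac\nu2-\frac14)\pi+o(1)$ as $l\to\infty$ for each fixed $\nu$. Therefore

$$j_{\nu,l}^2=H(m)+H_0(m)+o(1)\tag{6.6}$$

uniformly on each sector $\epsilon\le\theta\le\frac\pi2$, with $H_0$ continuous and homogeneous of degree zero.

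For $1\le l\le\nu$, Olver's expansion [14] gives $j_{\nu,l}=\nu z(\nu^{-2/3}\mathrm a_l)+O(\nu^{-1})$ uniformly. Here $\mathrm a_l$ is the $l$-th zero of the Airy function, and $z(\zeta)=\sec\theta$ is the smooth function determined by $\frac23(-\zeta)^{3/2}=\tan\theta-\theta$. Since $\mathrm a_l=-(\frac{3\pi}2(l-\frac14))^{2/3}+O(l^{-4/3})$, we get

$$j_{\nu,l}^2=H(m)+O\bigl((\nu/l)^{4/3}\bigr)\qquad(1\le l\le\nu).\tag{6.7}$$

Now regard $\theta=0$ as the only bad ray. Near it, $r=\kappa/\nu=(\tan\theta-\theta)/\pi$, so $\theta$ is an analytic function of $r^{1/3}$. Hence
$$H^{1/2}=\nu\sec\theta=\nu\bigl(1+r^{2/3}\psi(r^{1/3})\bigr)$$
with $\psi$ analytic and $\psi(0)\ne0$.

Consider the indices with $\nu\asymp T$ and $r\asymp\epsilon$. Since $\kappa\ge\frac34$, they exist only if $\epsilon\gg1/T$. By (6.7), two of them whose eigenvalues differ by at most one satisfy $|H(m)-H(m')|\ll\epsilon^{-4/3}$. So Lemma (6.2)(2) gives $\mathcal E\ll\epsilon^{1/4}T^2$ for these indices, and (6.4) holds for the disc. By (6.6), the rest of the proof of Theorem (6.3) applies without change. Since $D^2=\frac1{64}$, this proves the theorem. $\square$

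**Remark (6.8)** Some restriction on flat points is needed in Theorem (6.3). For $H=(m_1^6+m_2^6)^{1/3}$, the points with $m_1=m_1'\asymp T$ and $|m_2|,|m_2'|\le T^{2/3}$ give $\gg T^{7/3}$ pairs with bounded difference. Our results concern pair correlation only. The higher correlations and the gap distribution predicted in [1] are not treated, and the proof gives no rate of convergence.
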